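\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\inte}{\operatorname{int}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Maximal entropy and SRB measures for transitive flows]{Non-uniqueness of maximal entropy and SRB measures for transitive flows in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $k\ge2$ we construct a smooth, volume preserving, topologically mixing flow without singularities on the three-torus which has exactly $k$ ergodic measures of maximal entropy and exactly $k$ ergodic SRB measures, all fully supported. For transitive flows of positive entropy that become proper in some covering space, we prove that there is at most one measure of each kind.
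\end{abstract}

\maketitle

\section{Introduction}

In this paper we decide whether a transitive smooth flow with positive entropy on a three-manifold must have a unique measure of maximal entropy. Uniqueness is classical for transitive uniformly hyperbolic flows (\cite{bowen}), and it holds for geodesic flows of rank one (\cite{knieper}). Existence holds for all $C^\infty$ systems (\cite{newhouse}).

For surface diffeomorphisms the answer is known. F.~Rodriguez Hertz, M.~A.~Rodriguez Hertz, Tahzibi and Ures \cite{rrtu} proved that a transitive one has at most one SRB measure. Their idea has two parts. First, an ergodic homoclinic class carries at most one such measure. Second, transitivity forces rectangles made of stable and unstable arcs to cross, and Sard's Theorem makes the crossing transverse, so that there is only one class to consider. Buzzi, Crovisier and Sarig \cite{bcs} developed this idea to prove that a $C^\infty$ surface diffeomorphism with positive entropy has finitely many ergodic measures of maximal entropy, and exactly one if it is transitive.

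Much of this theory has been carried over to three-dimensional flows. Lima and Sarig \cite{ls} proved that there are at most countably many ergodic measures of maximal entropy, and Buzzi, Crovisier and Lima \cite{bcl} that each homoclinic class of measures contains at most one. Finiteness in class $C^\infty$ is due to Zang \cite{zang} for flows without singularities, and to Li and Liu \cite{liliu} and Buzzi, Crovisier, Lima, Luo and Yang \cite{bclly} in general. Ergodic homoclinic classes of flows are studied in \cite{jep}. To our knowledge, the step from transitivity to uniqueness has remained open, both for measures of maximal entropy and for SRB measures. We find a condition under which the rectangle argument works for flows, and we show that without it both uniqueness statements are false.

\subsection{Statement of results}

All flows in this paper are $C^\infty$, have no singularities, and act on a closed three-manifold. A flow is {\it transitive} if it has a dense forward orbit.

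\begin{theorem}\label{main}
For every $k\ge2$ there is a topologically mixing flow on $\TT^3$, with positive entropy and preserving a smooth volume $m$, which has exactly $k$ ergodic measures of maximal entropy and exactly $k$ ergodic SRB measures. Each of these measures has full support.
\end{theorem}

Thus the finiteness theorems of \cite{zang,liliu,bclly} cannot be improved by assuming transitivity, or even mixing.

We count the measures by means of homoclinic classes. Write $W^s$ and $W^u$ for the weak Pesin stable and unstable manifolds. Following \cite{rrtu}, the {\it ergodic homoclinic class} $\Lambda(\gamma)$ of a hyperbolic closed orbit $\gamma$ is the set of regular points $x$ such that
$$W^u(x)\pitchfork W^s(\gamma)\ne\emptyset\qquad\text{and}\qquad W^s(x)\pitchfork W^u(\gamma)\neq\emptyset .$$

\begin{theorem}\label{classes}
The flow in Theorem \ref{main} has exactly $k$ homoclinic classes of hyperbolic measures. The volume has $k$ ergodic components, which coincide mod $0$ with ergodic homoclinic classes $\Lambda(\gamma_1),\dots,\Lambda(\gamma_k)$. Each component is hyperbolic and Bernoulli, and has positive volume in every non-empty open set.
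\end{theorem}

In particular, the ergodicity theorem of \cite{rrtu} for conservative surface diffeomorphisms does not extend to flows either.

\begin{corollary}
A topologically mixing volume preserving flow in dimension three, whose Lyapunov exponents transverse to the flow are non-zero almost everywhere, need not be ergodic.
\end{corollary}

For diffeomorphisms in dimension three, and hence for flows in dimension four, transitive examples with several SRB measures or several measures of maximal entropy were known (\cite{kan,rrtu2}). They rely on a center direction, which is not available here.

\subsection{Uniqueness for flows with a proper lift}

Say that a flow $\varphi$ on $M$ {\it has a proper lift} if there is a covering $\tilde M\to M$ such that, for each compact $B\subset\tilde M$, the lifted flow satisfies $\tilde\varphi_t(B)\cap B=\emptyset$ for all large $t$. Suspensions, uniformly quasigeodesic flows and geodesic flows of surfaces without conjugate points have this property.

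\begin{theorem}\label{proper}
If a transitive flow has a proper lift, then all its ergodic measures of positive entropy are homoclinically related. Consequently it has at most one SRB measure and, if its topological entropy is positive, exactly one measure of maximal entropy.
\end{theorem}

The proof adapts the rectangle argument of \cite{rrtu}, and it shows what a counterexample has to do. An interior piece of one rectangle must reach the other rectangle, while the travel time blows up along the edge of that piece. We construct a flow that cuts out infinitely many small pieces in this way.

The cuts are made with mirror symmetric plugs, an idea of Wilson \cite{wilson}; volume preserving plugs appear in the work of G.~Kuperberg \cite{kuperberg}. Our plugs do not match entry and exit points. Instead, they realize discontinuous shears. Finitely many of them produce a $\ZZ/k\ZZ$ extension of an Anosov automorphism that is trivial for every invariant measure of the flow, but is topologically transitive. The use of measurable coboundaries to separate topological from ergodic behavior goes back to Furstenberg \cite{furstenberg} and Veech \cite{veech}.

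\section{Preliminaries}

\subsection{Non-uniform hyperbolicity and homoclinic classes}

An ergodic measure is {\it hyperbolic} if it has one positive and one negative Lyapunov exponent. For almost every point of such a measure, $W^s(x)$ and $W^u(x)$ are immersed surfaces, obtained by flowing the strong Pesin curves of $x$ (\cite{pesin}). Two hyperbolic measures $\mu,\mu'$ are {\it homoclinically related} if $W^u(x)\pitchfork W^s(x')\neq\emptyset$ and $W^s(x)\pitchfork W^u(x')\ne\emptyset$ for $\mu\times\mu'$-a.e.\ $(x,x')$. This is an equivalence relation (\cite{bcl}), and its classes are the {\it homoclinic classes of measures}. We identify a closed orbit with the measure it carries.

An invariant measure is {\it SRB} if it has a positive exponent a.e.\ and absolutely continuous conditional measures on unstable manifolds. For an ergodic measure with a positive exponent, this holds if and only if the entropy is the sum of the positive exponents (\cite{ly}). Almost every ergodic component of an SRB measure is SRB. A {\it horseshoe} is a locally maximal hyperbolic set on which the flow is a suspension of an infinite transitive subshift of finite type.

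We shall use the following known results.

\begin{theorem}\label{known}
For any flow as above:
\begin{enumerate}
\item Each ergodic measure of positive entropy is hyperbolic and is homoclinically related to the closed orbits of some horseshoe {\rm(\cite{katok,lianyoung,bcl})}.
\item Each homoclinic class of measures contains at most one ergodic SRB measure {\rm(\cite{rrtu,jep})}.
\item If the topological entropy is positive, there is an ergodic measure of maximal entropy {\rm(\cite{newhouse})}. Any such measure is the only one in its class, and its support contains the support of every measure in that class {\rm(\cite{bcl,bs})}.
\end{enumerate}
\end{theorem}

Item (2) is the Hopf argument. A typical unstable manifold of one measure lies almost entirely in its basin. If it crosses the stable lamination of the other measure transversely, absolute continuity gives it a set of positive area in the other basin.

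The assertion on supports in (3) is obtained as in \cite{bcs}. For each $\chi>0$, it is shown in \cite{bcl} that the measures in a given class whose non-zero exponents have modulus greater than $\chi$ all lift to a single irreducible topological Markov flow. Its roof is H\"older and bounded away from $0$ and $\infty$, and the coding map is continuous and preserves entropy. A measure of maximal entropy of such a Markov flow has full support by \cite{bs}. It remains to take $\chi$ small enough for the two measures under consideration.

\subsection{Horseshoes and Sard's Theorem}\label{rect}

Let $\cH$ be a horseshoe, and take a small disc transverse to the flow through a point of $\cH$. The local stable and unstable manifolds of $\cH$ trace two transverse laminations on this disc. Their leaves vary continuously in the $C^\infty$ topology, their holonomies are Lipschitz, and each non-empty open set of leaves has positive transverse Hausdorff dimension (see \cite{pt,bcs}).

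Two nearby stable leaves and two nearby unstable leaves bound a closed topological disc, which we call a {\it rectangle} of $\cH$. If the rectangle is small, the forward orbit of its stable sides and the backward orbit of its unstable sides stay close to $\cH$.

The Sard argument of \cite{rrtu} will be used in the following form.

\begin{theorem}[{\cite[Section 4]{bcs}}]\label{sard}
Consider a lamination on a surface with Lipschitz holonomies, whose leaves are $C^\infty$ and vary continuously in the $C^\infty$ topology. The leaves that are tangent somewhere to a given $C^\infty$ curve form a set of transverse Hausdorff dimension zero.
\end{theorem}

\section{Example}

Fix $k\geq2$. Let $\Sigma=\RR/k\ZZ\times\RR/\ZZ$, with coordinates $(x,y)$, and let $\sigma(x,y)=(x+1,y)$. Thus $\Sigma/\sigma=\TT^2$. The letter $K$ stands for large constants. We build the flow in three steps.

\subsection{First Step}

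We begin by realizing discontinuous shears by smooth flows.

Call a non-empty closed countable set $C\subset\RR/\ZZ$ {\it thin} if the lengths $\ell_1\ge\ell_2\ge\cdots$ of its complementary intervals, or {\it gaps}, satisfy $\ell_j=O(j^{-p})$ for every $p$. Non-empty finite sets are thin. Let $a$ be a bounded real function on the complement of $C$ that is affine on each gap, with rational and uniformly bounded slopes. The maps
$$H_a(x,y)=(x+a(y),y),\qquad V_a(x,y)=(x,y+a(x))$$
will be called {\it shears} of $\Sigma$. The {\it parameter} of a point is the argument of $a$, taken mod $1$. A shear is left undefined at points whose parameter is in $C$. Shears commute with $\sigma$, and the inverse of a shear is a shear.

\begin{lemma}\label{Phi}
If $C$ is thin, there is an increasing $C^\infty$ homeomorphism $\Phi$ of $\RR$, with $\Phi(y+1)=\Phi(y)+1$ and $|\Phi(y)-y|\le1$, such that
\begin{equation}\label{Phibounds}
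\dist(\Phi(y),C)\le\Phi'(y)\le K\dist(\Phi(y),C)^{1/2}.
\end{equation}
Moreover, for $a$ as above, the function $\hat a=(a\circ\Phi)\,\Phi'$, extended by zero to $\Phi^{-1}(C)$, is $C^\infty$.
\end{lemma}

\begin{proof}
Take numbers $\ell_j'$ proportional to $j^{-2}$ with sum $1$. Since $C$ has zero length, there is an orientation preserving circle homeomorphism $G$ that fixes a point of $C$ and maps the $j$-th gap $J_j$ affinely onto an interval of length $\ell'_j$. The function
$$\chi(t)=\Big(1+\exp\Big(\frac1t-\frac1{1-t}\Big)\Big)^{-1}$$
is a smooth homeomorphism of $[0,1]$. All its derivatives vanish at the endpoints, and $\chi'\ge\min(\chi,1-\chi)$. Put $\Phi=G^{-1}$ on $G(C)$, and let $\Phi:G(J_j)\to J_j$ be the affinely rescaled copy of $\chi$. We lift $\Phi$ to $\RR$ so that it has a fixed point.

On $G(J_j)$ the function $\Phi'$ is a bump whose $C^r$ norm is $O(\ell_jj^{2r+2})$. These norms are summable for each $r$, so the sum of the bumps is $C^\infty$. As $C$ has zero length, $\Phi$ is a primitive of this sum. The same estimate applies to $\hat a$, because $a$ and its slopes are bounded.

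The first inequality in \eqref{Phibounds} follows from the bound on $\chi'$. For the second, the integral of $\Phi'$ between $y$ and any zero of $\Phi'$ is at least $\Phi'(y)^2/(2\max|\Phi''|)$.
\end{proof}

\begin{lemma}\label{plug}
For each shear $S$ there is a $C^\infty$ vector field on $\Sigma\times[-1,1]$ that is nowhere zero, divergence free, $\sigma$-invariant and equal to $\partial_z$ near the boundary, and has the following properties.
\begin{enumerate}
\item If $\xi\in\Sigma$ has parameter $t\notin C$, the orbit of $(\xi,-1)$ reaches $(S\xi,1)$ after a time $\tau_S(t)$, where
$$\tau_S(t)\ge K^{-1}\dist(t,C)^{-1/2},\qquad|\tau_S'(t)|\le K\dist(t,C)^{-3}.$$
\item The remaining orbits fill a set of zero volume. It consists of a compact union $Z$ of closed orbits with zero exponents, and of orbits that converge to $Z$ in the future or in the past.
\end{enumerate}
\end{lemma}

\begin{proof}
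Let $S=H_a$; for $V_a$ exchange $x$ and $y$. Take an even smooth function $\beta:[-1,1]\to[0,1]$ that vanishes near $0$ and $\pm1$ and equals $1$ exactly when $1/3\le|z|\le2/3$. Take a smooth function $b$ supported in $(1/3,2/3)$ with integral $1$. Set
$$F(y,z)=(1-\beta(z))\,y+\beta(z)\Phi(y)$$
and consider the vector field
$$\dot x=\operatorname{sgn}(z)\beta(z)+b(z)\hat a(y),\qquad\dot y=-\partial_zF,\qquad\dot z=\partial_yF .$$
It is smooth, divergence free, independent of $x$ and $1$-periodic in $y$, and it preserves $F$ mod $1$. The component $\dot z=1-\beta+\beta\Phi'$ is positive except on
$$Z=\{\beta(z)=1,\ \Phi(y)\in C\},$$
where the field is $\pm\partial_x$. So there are no zeros. The set $Z$ is a union of annuli of closed orbits. Each of these orbits has one transverse multiplier equal to $1$, and hence both, since volume is preserved.

The level $F=t$ is the graph of an even function $y=y_t(z)$. If $t\in C$, its part with $\beta=1$ lies in $Z$. On the rest of the level $z$ is strictly increasing, so each orbit there tends to $Z$ in at least one time direction. There are countably many such levels, and this gives (2).

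If $t\notin C$, then $\dot z>0$ on the whole level. The orbit enters and leaves with $y=t$, and its displacement in $x$ is
$$\int_{-1}^1\frac{\operatorname{sgn}(z)\beta(z)}{\partial_yF(y_t(z),z)}\,dz+\int_{-1}^1b(z)a(t)\,dz=a(t),$$
because the first integrand is odd. Its travel time is
$$\tau_S(t)=\int_{-1}^1\frac{dz}{\partial_yF(y_t(z),z)} .$$
The part of this integral where $\beta=1$ gives the lower bound, by \eqref{Phibounds}.

Let $\delta=\dist(t,C)$. On the level we have $|\Phi(y)-t|\le1-\beta$. So either $1-\beta\ge\delta/2$, or else $\beta\geq1/2$ and $\Phi'(y)\ge\delta/2$. In both cases $\partial_yF\ge\delta/4$. Since $\partial_ty_t=1/\partial_yF$, differentiating the integral gives the bound on $\tau_S'$.
\end{proof}

Now let $T=S_q\circ\dots\circ S_1$ be a finite composition of shears, defined wherever all its factors can be applied in turn. Stack the corresponding plugs and glue the top of the last one to the bottom of the first, which we identify with $\Sigma$. We obtain a volume preserving flow without singularities on a manifold $M\cong\TT^3$. It commutes with $\sigma$, and its first return map to $\Sigma$ is $T$. We denote by $Z$ the union of the sets $Z$ of all the plugs.

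Let $\tau$ be the return time. For $\xi\in\Sigma$, consider for each $i$ the distance from the parameter of $S_{i-1}\cdots S_1\xi$ to the thin set of $S_i$. Let $d(\xi)$ be the least of these distances, with $d=0$ where $T$ is undefined. Both $\tau$ and $d$ descend to $\TT^2$. Lemma \ref{plug} and the bound on the slopes give, for $d(w)>0$,
\begin{equation}\label{lower}
\tau(w)\ge K^{-1}d(w)^{-1/2},
\end{equation}
and, whenever $|v-w|\le d(w)/K$,
\begin{equation}\label{lip}
d(v)\ge d(w)/2,\qquad|\tau(v)-\tau(w)|\le Kd(w)^{-3}|v-w| .
\end{equation}
The closed set $\cS=\{d=0\}\subset\TT^2$ is contained in a countable union of segments with rational directions.

\subsection{Second Step}

We now choose the pieces to be cut out. Let
$$A=\begin{pmatrix}2&1\\1&1\end{pmatrix}$$
act on $\TT^2$, and let $\lambda>1$ be its larger eigenvalue. Regard $Q=(-\frac12,\frac12)^2$ as a subset of $\TT^2$, with coordinates $w=(u,y)$. Let $Q_l\subset Q$ be the strip $2^{-l-1}<y<2^{-l}$.

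\begin{lemma}\label{towers}
There are integers $N_n\ge1$ and open squares $D_n$, $n\geq1$, with horizontal and vertical sides of length $\delta_n\le N_n^{-2}$, such that:
\begin{enumerate}
\item the closures of $D_n$ and $D_n'=A^{N_n}D_n$ lie in $Q_{2n}$ and $Q_{2n+1}$ respectively;
\item in each non-empty open set, the function
$$\psi=\sum_{n\ge1}\sum_{l=1}^{N_n}\one_{A^lD_n}:\TT^2\to\{0,1,\dots,\infty\}$$
takes every sufficiently large integer value on a set of positive area.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B_1,B_2,\dots$ be a basis of non-empty open sets. Let $\psi_i$ be the part of the sum with $n\le i$, so that $\psi_0=0$, and put
$$U(j,r,i)=B_j\cap\inte\{\psi_i=r\}.$$

At step $n$, consider the finitely many non-empty sets $U(j,r,i)$ with $j\le n$ and $i<n$. Choose $w_n\in Q_{2n}$ with dense forward orbit. Choose $N_n$ so that the orbit segment $Aw_n,\dots,A^{N_n}w_n$ meets all these sets and ends in $Q_{2n+1}$. Let $D_n$ be centered at $w_n$, with $\delta_n\le N_n^{-2}$. We take it so small that (1) holds, that the sets $A^lD_n$, $1\le l\le N_n$, are disjoint, and that their total area is less than $4^{-n}$ times the area of each of the sets considered.

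Suppose that $U(j,r,i)\ne\emptyset$ and $j\le i$. The area condition shows that $\psi=r$ on at least two thirds of this set. Also $U(j,r+1,i+1)\neq\emptyset$, because the orbit segment chosen at step $i+1$ meets $U(j,r,i)$. Finally, for each $j$ some $U(j,r,j)$ is non-empty, since $\psi_j$ is locally constant off finitely many segments. Item (2) follows by induction on $r$.
\end{proof}

Define $c=\sum_n(\one_{D_n}-\one_{D'_n})$, a function with values in $\{-1,0,1\}$. Then
\begin{equation}\label{cob}
\psi(Aw)=\psi(w)+c(w).
\end{equation}
It will be important that $\psi$ can be read either from the past or from the future of a point:
\begin{equation}\label{pastfuture}
\psi(w)=\sum_n\sum_{l=1}^{N_n}\one_{D_n}(A^{-l}w)=\sum_n\sum_{l=0}^{N_n-1}\one_{D'_n}(A^{l}w).
\end{equation}

\subsection{Third Step}

Write $x=s+u$, with $s\in\ZZ/k\ZZ$ and $|u|<1/2$. This identifies $\Sigma$, minus finitely many circles, with $\ZZ/k\ZZ\times Q$. We call $s$ the {\it sheet} of the point.

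\begin{lemma}\label{word}
There is a finite composition of shears $T$ such that, wherever it is defined,
\begin{equation}\label{T}
T(s,w)=(s+c(w),Aw).
\end{equation}
The set $\cS$ contains the boundaries of $Q$, $D_n$ and $D'_n$, and
\begin{equation}\label{slow}
\tau\ge N_n/K\quad\text{on }D_n\setminus\cS,
\end{equation}
with $K$ independent of $n$.
\end{lemma}

\begin{proof}
For $t\notin\frac12+\ZZ$ write $t=[t]+\langle t\rangle$, where $[t]$ is the nearest integer. Let $H=H_{-\langle\cdot\rangle}$ and $V=V_{\langle\cdot\rangle}$. We use the familiar factorization of a rotation into three shears (\cite{paeth}). The map $\rho=HVH$ acts by
$$(s+u,y)\mapsto(s+u-y,y)\mapsto(s+u-y,u)\mapsto(s-y,u).$$
So $\rho$ turns each of the $k$ squares by a right angle and preserves the sheet. Both $\rho$ and $\rho^{-1}$ are undefined on the boundaries of the squares.

Vertical shears preserve the sheet too. Given $a$, let $\check a(t)=a(-t)$. Then $\bar H_a=\rho^{-1}V_{\check a}\,\rho$ satisfies
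$$\bar H_a(s,u,y)=(s,\langle u+a(y)\rangle,y).$$
In particular $\bar A=\bar H_{\langle\cdot\rangle}V$ is the map $(s,w)\mapsto(s,Aw)$. On the other hand, $G_a=\bar H_{-a}H_a$ changes only the sheet:
$$G_a(s,u,y)=(s+[u+a(y)],u,y).$$

Each of the polygons $D_n$, $D'_n$ has the form $\{L(y)<u<R(y),\ y\in J\}$, and the intervals $J$ have pairwise disjoint closures. On these intervals we define
$$(a_1,a_2)=\begin{cases}(\frac12-L,\ \frac12-R)&\text{for }D_n,\\(\frac12-R,\ \frac12-L)&\text{for }D'_n,\end{cases}$$
and we put $a_1=a_2=0$ elsewhere. Let $C$ consist of $0$ and the heights of all the vertices. Each strip $Q_l$ contributes at most four heights, so $C$ is thin. The functions $a_1,a_2$ are bounded and are affine on the gaps of $C$. Their slopes are rational and have modulus at most $2$, because the sides of $D'_n$ are parallel to the columns of $A^{N_n}$. Thus $a_1$ and $a_2$ define shears.

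Now $[u+\frac12-L]$ equals $1$ for $u>L$ and $0$ for $u<L$, and likewise for $R$. Hence $[u+a_1(y)]-[u+a_2(y)]=c(u,y)$, and
$$T=\bar A\,G_{a_2}^{-1}G_{a_1}$$
satisfies \eqref{T}. A boundary point of one of the polygons has either $y\in C$ or $u+a_i(y)=\frac12$ for some $i$. So $T$ is undefined there, as it is on $\partial Q$.

The first factor of $T$ is $H_{a_1}$. Therefore $d\le\delta_n\le N_n^{-2}$ on $D_n$, and \eqref{slow} follows from \eqref{lower}.
\end{proof}

Our example is the flow $\varphi$ associated with this $T$, up to a small time change that will be made in \S\ref{mixing}. Its vector field $X$ satisfies $dz(X)\ge0$. So it is a $C^\infty$ limit of the fields $X+\varepsilon\partial_z$, which generate suspension flows and have proper lifts.

\section{Ergodic components and homoclinic classes of the example}

In this section we prove Theorems \ref{main} and \ref{classes}. For $i\in\ZZ/k\ZZ$, let
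$$\Sigma_i=\{(s,w):\ A^nw\notin\cS\ \ \forall n\in\ZZ,\ \ \psi(w)<\infty,\ \ s-\psi(w)\equiv i\},$$
and let $M_i$ be the union of the orbits of $\varphi$ through $\Sigma_i$. By \eqref{cob} and \eqref{T}, the sets $\Sigma_i$ are $T$-invariant. Hence the Borel sets $M_i$ are disjoint, and $\sigma(M_i)=M_{i+1}$. The projection $\Sigma_i\to\TT^2$ is injective and conjugates $T$ to a restriction of $A$.

\subsection{Invariant measures}

\begin{lemma}\label{measures}
Every ergodic probability $\mu$ of $\varphi$ is carried either by a closed orbit in $Z$ or by one of the sets $M_i$. Those carried by $M_i$ correspond bijectively to the ergodic probabilities $\nu$ of $A$ with $\nu(\cS)=0$ and $\int\tau\,d\nu<\infty$, and $(\varphi,\mu)$ is the special flow over $(A,\nu)$ with roof $\tau$. Such a measure $\mu$ is hyperbolic. Its entropy and its non-zero exponents are
\begin{equation}\label{abramov}
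\frac{h_\nu(A)}{\int\tau\,d\nu}\qquad\text{and}\qquad\pm\frac{\log\lambda}{\int\tau\,d\nu}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\nu$ be $A$-invariant, with $\nu(\cS)=0$ and $\int\tau\,d\nu<\infty$. The squares $D_n$ are disjoint, so \eqref{slow} gives
$$\int\psi\,d\nu=\sum_nN_n\,\nu(D_n)\le K\int\tau\,d\nu<\infty .$$
Thus $\psi$ is finite $\nu$-a.e. It follows that $\nu$ has exactly one lift to each $\Sigma_i$, and that every lift of $\nu$ to $\Sigma$ is carried by the union of these sets.

Suppose now that $\mu(Z)=0$. By Poincar\'e recurrence and Lemma \ref{plug}(2), almost every orbit crosses $\Sigma$ infinitely often in both time directions. So $\mu$ is the suspension of an ergodic probability of $T$ with integrable return time. Applying the previous paragraph to its projection proves the first two assertions.

The value of the entropy is Abramov's formula. The derivative of $T$ is the matrix $A$ at every point of its domain. Computing the exponents of the linear Poincar\'e flow along the return times to $\Sigma$ gives the second expression in \eqref{abramov}.
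\end{proof}

\begin{proposition}\label{srb}
The normalized restrictions $m_i$ of the volume to the sets $M_i$ are its ergodic components. They have full support, and they are the only ergodic SRB measures.
\end{proposition}

\begin{proof}
By Lemma \ref{plug}, the volume is the suspension of the area of $\Sigma$. In particular $\tau$ is Lebesgue integrable, and $m_i$ is the measure on $M_i$ that corresponds to Lebesgue measure on $\TT^2$. So it is ergodic.

By Lemma \ref{towers}(2), the set $\Sigma_i$ has positive area in every non-empty open subset of $\Sigma$. The orbits through $\Sigma$ are dense in $M$, and hence $m_i$ has full support.

The closed orbits in $Z$ have no positive exponent. By \eqref{abramov}, an ergodic measure on $M_i$ is SRB if and only if $h_\nu(A)=\log\lambda$. This happens exactly when $\nu$ is Lebesgue measure.
\end{proof}

\subsection{Homoclinic classes}

Let $L^s(w)$ and $L^u(w)$ be the stable and unstable lines of $A$ through $w$. Their directions are irrational, so each of them meets $\bigcup_{n\in\ZZ}A^n\cS$ in an at most countable set.

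\begin{proposition}\label{related}
Two hyperbolic measures of $\varphi$ are homoclinically related if and only if they are carried by the same set $M_i$.
\end{proposition}

\begin{proof}
Let $\mu$ be ergodic on $M_i$, and let $\xi=(s,w)\in\Sigma_i$ be typical for the induced measure. Project a short piece of the strong stable curve of $\xi$ to $\Sigma$ along the flow. We obtain an open arc $I^s(\xi)\ni\xi$ inside the sheet of $\xi$. All forward iterates of $T$ are defined on this arc, and its images remain small. By \eqref{T}, it projects to a segment of $L^s(w)$.

The forward images of this segment are connected and avoid $\cS$, which contains every $\partial D'_n$. By \eqref{pastfuture}, $\psi$ is constant on the segment. In the same way, using the past and the squares $D_n$, we obtain an unstable segment $I^u(\xi)\subset W^u(\xi)$ on which the sheet and $\psi$ are constant. By recurrence, we may assume that the sizes of $I^s(T^n\xi)$ and $I^u(T^{-n}\xi)$ around their base points are each bounded below for infinitely many $n>0$.

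Suppose that $\xi\in\Sigma_i$ and $\xi'\in\Sigma_{j}$ are typical for two hyperbolic measures, and that $W^u(\xi)$ meets $W^s(\xi')$. An orbit in the intersection crosses $\Sigma$ infinitely often in both directions. It passes through some $I^u(T^{-n}\xi)$, so it lies in $M_i$. It also passes through some $I^s(T^{n'}\xi')$, so it lies in $M_j$. Hence $i=j$.

Conversely, let us show that $\mu$ is related to $m_i$. Fix $\xi=(s,w)$ as above. Only countably many stable lines contain a point of $L^u(w)\cap\bigcup_nA^n\cS$. So, for Lebesgue almost every $\xi'=(s',w')\in\Sigma_i$, there is a point $v\in L^u(w)\cap L^s(w')$ whose whole orbit avoids $\cS$.

For suitable $n,n'>0$, the points $A^{-n}v$ and $A^{n'}v$ lie in the projections of $I^u(T^{-n}\xi)$ and $I^s(T^{n'}\xi')$. In particular $\psi$ is finite along the orbit of $v$, and $v$ has a lift $\zeta\in\Sigma_i$. On $\Sigma_i$ the value of $\psi$ determines the sheet. Therefore
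$$T^{-n}\zeta\in I^u(T^{-n}\xi)\qquad\text{and}\qquad T^{n'}\zeta\in I^s(T^{n'}\xi').$$
So $\zeta\in W^u(\xi)\cap W^s(\xi')$, and the intersection is transverse because $DT=A$. Exchanging stable and unstable gives the other intersection.
\end{proof}

\subsection{Mixing}\label{mixing}

Write $\tau_n=\sum_{j=0}^{n-1}\tau\circ A^j$. The next lemma is a Liv\v sic type statement for our unbounded roof.

\begin{lemma}\label{livsic}
Suppose that $\omega\in\RR$ and that a measurable function $g:\TT^2\to S^1$ satisfies $g\circ A=e^{\mathrm i\omega\tau}g$ Lebesgue a.e. If $A^qp=p$ and the orbit of $p$ avoids $\cS$, then $\omega\tau_q(p)\in2\pi\ZZ$.
\end{lemma}

\begin{proof}
For $\kappa>0$ put
$$P^\pm_\kappa=\{w:\ d(A^{\pm n}w)\ge\kappa/(1+n^2)\ \ \forall n\ge0\},\qquad P_\kappa=P^+_\kappa\cap P^-_\kappa .$$
By \eqref{lower}, $d^{-1/2}$ is integrable. So Birkhoff's Theorem shows that almost every point lies in some $P_\kappa$. By \eqref{lip}, there are $r_\kappa,K_\kappa>0$ such that, if $w\in P_\kappa^+$ and $v$ lies on the stable segment of radius $r_\kappa$ around $w$, then
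\begin{equation}\label{sum}
v\in P^+_{\kappa/2}\qquad\text{and}\qquad\sum_{n\ge0}|\tau(A^nv)-\tau(A^nw)|\le K_\kappa|v-w|.
\end{equation}
The same holds in the past for $P_\kappa^-$ and unstable segments.

We claim that $g$ is Lipschitz on a subset of full measure of $P_\kappa$. Take a compact set of area greater than $1/2$ on which $g$ is continuous. Let $\Omega$ be the set of points that visit it with frequency greater than $1/2$ in both time directions, and along whose orbit the equation for $g$ holds. This set has full measure.

If the points $v,w$ in \eqref{sum} belong to $\Omega$, then $|g(A^nv)-g(A^nw)|\to0$ along a subsequence. Hence $|g(v)-g(w)|\le|\omega|K_\kappa|v-w|$, and similarly on unstable segments. For almost every pair of nearby points $w,w'\in P_\kappa$, the stable segment of $w$ meets the unstable segment of $w'$ at a point of $\Omega$, by Fubini's Theorem. So a Lipschitz bound holds for almost every pair in $P_\kappa$. Now keep only those $w$ that lie in the support of the area restricted to $P_\kappa$ and satisfy the bound for almost every $w'$. Two such points can be compared through a third point arbitrarily close to one of them. This proves the claim.

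Choose linear coordinates $(\alpha,\alpha')$ centered at $p$ in which $A^q$ is the map $(\alpha,\alpha')\mapsto(\lambda^q\alpha,\lambda^{-q}\alpha')$. We work in a box so small that $d$ is bounded below on it and on its first $q$ iterates.

Almost every point $(\alpha,\alpha')$ lies in some $P_\kappa$. By \eqref{lip}, the point $(\alpha,0)$ then satisfies the inequality defining $P^+_{\kappa/2}$ for all large $n$. Moreover, its orbit avoids $\cS$ for all but countably many $\alpha$. The same applies in the past to $(0,\alpha')$. So for almost every $(\alpha,\alpha')$ there is $\kappa>0$ with $(\alpha,0)\in P^+_\kappa$ and $(0,\alpha')\in P^-_\kappa$. Consider
$$w_n=(\lambda^{-nq}\alpha,\alpha'),\qquad A^{nq}w_n=(\alpha,\lambda^{-nq}\alpha').$$
By \eqref{sum} and the choice of the box, for large $n$ all these points lie in a single set $P_{\kappa'}$, where we may take $\kappa'$ rational. For almost every $(\alpha,\alpha')$ they also lie in $\Omega$ and in the subset given by the claim. Then $g(w_n)$ and $g(A^{nq}w_n)$ converge, and so does $e^{\mathrm i\omega\tau_{nq}(w_n)}$.

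The function $f=\tau_q-\tau_q(p)$ is Lipschitz on the box and vanishes at $p$. Therefore
\begin{align*}
\tau_{nq}(w_n)-n\tau_q(p)&=\sum_{j=0}^{n-1}f(\lambda^{(j-n)q}\alpha,\lambda^{-jq}\alpha')\\
&\longrightarrow\sum_{j\ge0}f(0,\lambda^{-jq}\alpha')+\sum_{j\ge1}f(\lambda^{-jq}\alpha,0).
\end{align*}
It follows that $e^{\mathrm in\omega\tau_q(p)}$ converges as $n\to\infty$. This forces $e^{\mathrm i\omega\tau_q(p)}=1$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{classes}]
By \eqref{abramov}, the measures $m_i$ have positive entropy, so the flow has a horseshoe. Its closed orbits are not in $Z$. Hence $A$ has two distinct periodic orbits that avoid $\cS$. Let $p$ be a point of the first one.

Replace the vector field $X$ by $X/(1+\theta)$. Here $\theta\ge0$ is smooth, $\sigma$-invariant, and supported in small flow boxes just above the $k$ lifts of $p$, where $X=\partial_z$. The new flow preserves the smooth volume $(1+\theta)\,dx\,dy\,dz$ and has the same return map. The roof $\tau$ increases by a smooth function, so all the previous results remain valid. We choose $\theta$ so that the sums of $\tau$ over the two periodic orbits have irrational ratio.

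By Lemma \ref{livsic}, the special flow $(\varphi,m_i)$ now has no eigenvalue $\omega\neq0$, that is, it is weakly mixing. A weakly mixing hyperbolic ergodic component of positive volume is Bernoulli (\cite{pesin,ow}). Since $m_i$ has full support, $\varphi$ is topologically mixing.

By Lemma \ref{measures} and Proposition \ref{related}, there are exactly $k$ homoclinic classes of measures, one for each $M_i$. By Theorem \ref{known}(1), the $i$-th class contains a closed orbit $\gamma_i$. The proof of Proposition \ref{related} shows that $m_j(\Lambda(\gamma_i))$ is $1$ if $j=i$ and $0$ otherwise. Together with Proposition \ref{srb}, this proves Theorem \ref{classes} and the assertions on SRB measures.

Finally, by Theorem \ref{known}(3), some class contains an ergodic measure of maximal entropy, and no class contains two. The symmetry $\sigma$ preserves entropy and permutes the $k$ classes cyclically. So each class contains exactly one such measure. Its support contains that of $m_i$, which is all of $M$.
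\end{proof}

\section{Uniqueness for transitive flows with a proper lift}

In this section we prove Theorem \ref{proper}. Its main ingredient is the following version for flows of the crossing argument in \cite{rrtu}.

\begin{proposition}\label{cross}
Let $\cH_1,\cH_2$ be disjoint horseshoes of a transitive flow with a proper lift. Then $W^u(x_1)\pitchfork W^s(x_2)\ne\emptyset$ for some $x_1\in\cH_1$ and $x_2\in\cH_2$.
\end{proposition}

\begin{proof}
Take disjoint neighborhoods $U_i$ of $\cH_i$. We choose rectangles $R_i\subset U_i$ of $\cH_i$, as in \S\ref{rect}, so small that the forward orbit of the stable sides of $R_1$ stays in $U_1$ and the backward orbit of the unstable sides of $R_2$ stays in $U_2$.

Choose $R_1$ first. The unstable manifolds of its corners meet a small transverse disc through a point of $\cH_2$ in countably many $C^\infty$ curves. By Theorem \ref{sard}, the stable leaves of $\cH_2$ that are tangent to one of these curves have transverse dimension zero. We choose the stable sides of $R_2$ outside this set. It is now enough to find an orbit going from an unstable side of $R_1$ to a stable side of $R_2$.

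By transitivity, some forward orbit goes from the interior of $R_1$ to the interior of $R_2$. Lift it to the covering on which the flow is proper, and let $\tilde R_1,\tilde R_2$ be the lifts of the rectangles at its two ends. The set
$$\Gamma=\{(x,t)\in\tilde R_1\times[0,\infty):\ \tilde\varphi_t(x)\in\tilde R_2\}$$
is non-empty, and it is compact by properness. Define $\pi_1(x,t)=x$ and $\pi_2(x,t)=\tilde\varphi_t(x)$ on $\Gamma$, and let $\Gamma_i=\pi_i^{-1}(\partial\tilde R_i)$. By the choice of the rectangles, $\pi_1(\Gamma)$ misses the stable sides of $\tilde R_1$, and $\pi_2(\Gamma)$ misses the unstable sides of $\tilde R_2$. So any point of $\Gamma_1\cap\Gamma_2$ gives the orbit we want.

Suppose that $\Gamma_1\cap\Gamma_2=\emptyset$. If $(x,t)\in\Gamma_1$, then $x$ flows to the interior of $\tilde R_2$, and so do all nearby points of $\partial\tilde R_1$. Thus $\pi_1(\Gamma_1)$ is open and closed in the circle $\partial\tilde R_1$. It misses the stable sides, so it is empty. Reversing time, we see that $\Gamma_2$ is empty as well. But then $\pi_1(\Gamma)$ is a non-empty compact open subset of the open disc $\inte\tilde R_1$, which is impossible.
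\end{proof}

\begin{proof}[Proof of Theorem \ref{proper}]
Let $\mu_1,\mu_2$ be ergodic measures of positive entropy, and let $\cH_1,\cH_2$ be the horseshoes given by Theorem \ref{known}(1). The closed orbits of each horseshoe are dense in it and are homoclinically related to each other.

If the horseshoes have a common point, then closed orbits of $\cH_1$ and $\cH_2$ passing near that point are homoclinically related. If they are disjoint, apply Proposition \ref{cross} in both orders. The transverse intersections persist when $x_1$ and $x_2$ are replaced by nearby periodic points of the horseshoes, and the inclination lemma shows again that the closed orbits of $\cH_1$ and $\cH_2$ are related.

In both cases $\mu_1$ and $\mu_2$ belong to the same class. Ergodic SRB measures have positive entropy, so items (2) and (3) of Theorem \ref{known} finish the proof.
\end{proof}

\end{document}
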